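\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\CC}{\mathbb C}
\newcommand{\MM}{\mathbb M}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\CS}{\operatorname{CS}}

\title{On thin-tall spaces of uncountable width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{locally compact scattered space, superatomic Boolean algebra, cardinal sequence, Mitchell model}

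\begin{document}

\begin{abstract}
We prove that in the Mitchell model every locally compact scattered space has at most $\om_1$ non-empty levels of size $\leq\om_1$. So, relative to an inaccessible cardinal, it is consistent that there is no locally compact scattered space of width $\om_1$ and height $\om_2$. This settles a long-standing problem. The proof applies to $\mu^+$ in place of $\om_1$ whenever $\mu^{<\mu}=\mu$.

In the other direction, we construct a locally compact scattered space of width $\la$ and height $\la^+$ from $2^{<\la}=\la$ if $\la$ is regular, and from $2^{<\la}=\la$ and $\square_\la$ if $\la$ is singular. Hence CH yields a space of width $\om_1$ and height $\om_2$, and the non-existence of such a space is equiconsistent with an inaccessible cardinal.
\end{abstract}

\maketitle

\section{Introduction}

A space is called \emph{LCS} if it is locally compact, Hausdorff and scattered. We write $X^{(\al)}$ for the $\al$-th Cantor--Bendixson derivative of $X$ and $I_\al(X)=X^{(\al)}\setminus X^{(\al+1)}$ for its $\al$-th \emph{level}. The \emph{height} $\hgt(X)$ is the first $\al$ with $X^{(\al)}=\emptyset$, and the \emph{width} of $X$ is the supremum of the sizes of its levels. The \emph{cardinal sequence} $\CS(X)$ lists the sizes of the infinite levels. The constant sequence of length $\al$ with value $\la$ is written $\langle\la\rangle_\al$, and $X$ is \emph{$\la$-thin-tall} if $\CS(X)=\langle\la\rangle_{\la^+}$. By Stone duality, all the results below are also results on superatomic Boolean algebras. For a survey, see \cite{ba}.

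Juh\'asz and Weiss \cite{jw} constructed in ZFC an LCS space of width $\om$ and height $\al$ for each non-zero $\al<\om_2$. Height $\om_2$ is consistent by a theorem of Baumgartner and Shelah \cite{bs}. It is impossible under CH and, as Just \cite{ju} proved, in the Cohen model. In that model, and in the random model, no LCS space even has $\om_2$ countable non-empty levels \cite{jsss2,ku}. The positive result was extended by Soukup \cite{so} and then by Mart\'{\i}nez and Soukup \cite{ms1}. The latter obtained a model with large continuum that realizes every sequence of infinite cardinals $\leq 2^\om$ of length $<\om_3$ whose value at ordinals of cofinality $\om_2$ is $\om$.

For the sequence $\langle\om_1\rangle_{\om_2}$, however, it was not known whether any hypothesis beyond ZFC is needed. Mart\'{\i}nez \cite{ma1} showed that a $\la$-thin-tall space can be added by forcing if $\la^{<\la}=\la$, and Koepke and Mart\'{\i}nez \cite{km} obtained one from a simplified $(\la,1)$-morass. Juh\'asz, Shelah, Soukup and Szentmikl\'ossy \cite{jsss1} found in ZFC an LCS space of height $\om_2$ with $\om_1$ isolated points, but its width is $\om_2$. Their Problems 1 and 2 are the following; the first was already a long-standing question at the time.

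\begin{enumerate}
\item Does ZFC prove that some LCS space has width $\om_1$ and height $\om_2$?
\item Does ZFC prove that LCS spaces with $\om_1$ isolated points attain every height below $\om_3$?
\end{enumerate}

The analogue of (1) for locally Lindel\"of scattered P-spaces has a positive answer \cite{ms3}. The closest negative result is due to Baumgartner \cite{bs}: in the Mitchell model, $\langle\om_1\rangle_{\om_1}{}^\frown\langle\om_2\rangle$ is not a cardinal sequence.

We answer both questions negatively. The second needs only a short argument with the ranks of Galvin and Hajnal \cite{gh}. A \emph{Cantor scheme} is a family $\langle K_s:s\in 2^{<\om}\rangle$ of non-empty compact sets in which $K_{s^\frown0}$ and $K_{s^\frown1}$ are disjoint subsets of $K_s$. An LCS space contains no Cantor scheme, because a compact scattered space cannot be mapped continuously onto $2^\om$.

\begin{proposition}\label{bound}
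If $2^\om=\om_1$ and $2^{\om_1}=\om_2$, then there is an $\eta<\om_3$ such that every LCS space with at most $\om_1$ isolated points has height at most $\eta$.
\end{proposition}

\begin{proof}
For $g,h:\om_1\to\om_2$, write $g<^*h$ if $g(\xi)<h(\xi)$ for all large $\xi$. This is a well-founded relation on a set of size $\om_2$, so the ranks $\|g\|$ are all below some $\eta<\om_3$.

For an LCS space $Y$, let $T(Y)$ consist of the finite non-empty families of pairwise disjoint non-empty compact open subsets of $Y$. Put $s\prec t$ if every member of $t$ includes two members of $s$. As $Y$ contains no Cantor scheme, $\prec$ is well-founded.

Now let $X$ be an LCS space with $I_0(X)\subset\om_1$, and let $X_\xi$ be the closure of $I_0(X)\cap\xi$ for $\xi<\om_1$. By CH we have $|T(X_\xi)|\leq\om_1$. If $t\in T(X)$, then $\{K\cap X_\xi:K\in t\}\in T(X_\xi)$ for all large $\xi$. Let $g_t(\xi)<\om_2$ be its rank there, and put $g_t(\xi)=0$ for the remaining $\xi$. Then $s\prec t$ implies $g_s<^*g_t$. If $\be<\al$, a compact open set meeting $X^{(\al)}$ includes two disjoint compact open sets meeting $X^{(\be)}$. So, by induction on $\al$, if every member of $t$ meets $X^{(\al)}$ then $\|g_t\|\geq\al$. Hence $X^{(\eta)}=\emptyset$.
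\end{proof}

The bound depends on the model, since each particular $\langle\om_1\rangle_\al$ with $\al<\om_3$ can be realized together with GCH \cite{ms2}.

Question (1) is answered in Theorem \ref{negative}: in the Mitchell model, no LCS space has $\om_2$ non-empty levels of size $\leq\om_1$. The main point is that the traces of the compact open sets on the isolated points are all added over one intermediate model by Cohen forcing alone.

In Theorem \ref{positive} we show that the failure of CH in this model is unavoidable: a $\la$-thin-tall space exists whenever $\la^{<\la}=\la$, with no forcing and no morass. According to the introduction of \cite{jsss1}, this implication had been stated in the literature by mistake. What is proved in \cite{jsss1} from $\la^{<\la}=\la$ is that there is an LCS space of height $\la^+$ with $\la$ isolated points. Our construction also applies to singular cardinals, for which we know of no earlier example (see \cite{ma2} for questions on this case). In particular, in $L$ there are $\la$-thin-tall spaces for all infinite $\la$.

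We will use without mention that the compact open sets form a base of an LCS space $X$ and that $I_\al(X)$ is dense in $X^{(\al)}$. We also need the following well-known fact.

\begin{lemma}\label{unsplit}
Let $X$ be an LCS space and let $a\subset X$ have infinite cardinality $\mu$. Then there is a $b\in[a]^\mu$ such that $|b\cap K|<\mu$ or $|b\setminus K|<\mu$ for every compact open $K\subset X$.
\end{lemma}

\begin{proof}
Otherwise, every member of $[a]^\mu$ is divided by some compact open set into two parts of size $\mu$. Repeated division produces a Cantor scheme.
\end{proof}

\section{A consistency result on small levels}

This section is devoted to the following theorem.

\begin{theorem}\label{negative}
Let $\mu$ be a regular cardinal with $\mu^{<\mu}=\mu$, and let $\ka>\mu$ be inaccessible. There is a generic extension, preserving the cardinals $\leq\mu^+$ and $\geq\ka$, in which $2^\mu=\mu^{++}=\ka$ and every LCS space has at most $\mu^+$ non-empty levels of size $\leq\mu^+$. In particular, no LCS space in this extension has width $\mu^+$ and height $\mu^{++}$.
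\end{theorem}

Question (1) is the case $\mu=\om$. Throughout this section, $\la=\mu^+$.

We use Mitchell's forcing \cite{mi}, in the form that collapses at successor cardinals. For $I\subset\ka$, let $\CC_I$ be the set of functions $p$ with $\dom p\in[I]^{<\mu}$ and values in ${}^{<\mu}\mu$, ordered by coordinatewise extension. It adds a Cohen function from $\mu$ to $\mu$ at each coordinate in $I$. A \emph{term} is a function $t$ whose domain is a set of at most $\mu$ successor cardinals in $(\la,\ka)$, such that each $t(\al)$ is a nice $\CC_\al$-name for a partial function from $\la$ to $\al$ of size $\leq\mu$. The conditions of $\MM$ are the pairs $(p,t)$ where $p\in\CC_\ka$ and $t$ is a term. We put $(p',t')\leq(p,t)$ if $p'\leq p$, $\dom t'\supset\dom t$, and
\[
p'\res\al\Vdash t'(\al)\supset t(\al)\qquad\text{for all }\al\in\dom t.
\]
For $\de<\ka$, put $(p,t)\res\de=(p\res\de,t\res\de)$ and $\MM_\de=\{r\res\de:r\in\MM\}$.

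Let $G$ be $\MM$-generic over $V$. We denote the induced filters on $\MM_\de$ and $\CC_I$ by $G_\de$ and $C_I$. The following properties are standard; see \cite{mi,ab}.

\begin{enumerate}[(M1)]
\item $\MM$ is $\ka$-c.c., adds no sequences of length $<\mu$ of elements of $V$, preserves $\la$, and forces $2^\mu=\la^+=\ka$.
\item Every $\mu$-sequence of elements of $V$ in $V[G]$ belongs to $V[C_S]$ for some $S\in([\ka]^{\leq\mu})^V$. If it lies in $V[G_\de]$, we may take $S\subset\de$.
\item For $\de<\ka$ we have $|\MM_\de|<\ka$. Over $V[G_\de]$, the filter $C_{\ka\setminus\de}$ is generic for $\CC_{\ka\setminus\de}$, and $G$ is generic for the suborder $\{r\in\MM:r\res\de\in G_\de\}$.
\end{enumerate}

Here (M2) comes from Easton's lemma, since $\MM$ and $\MM_\de$ are projections of the product of their $\la$-c.c.\ Cohen part with a $\la$-closed forcing.

For the next two lemmas, fix a limit cardinal $\de$ of $V$ with $\la<\de<\ka$, and put
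\[
W=V[G_\de],\qquad \QQ=\{r\in\MM:r\res\de\in G_\de\}.
\]

\begin{definition}
Work in $W$, and let $\chi$ be a large regular cardinal. A model $N\prec H(\chi)$ is \emph{suitable} if $|N|=\mu$, ${}^{<\mu}N\subset N$ and $\MM,\QQ,\de\in N$. A condition $q\in\QQ$ is \emph{strongly $N$-generic} if it forces the generic filter to meet every dense subset of $\QQ\cap N$ that lies in $W$.
\end{definition}

Strong genericity is a notion due to Mitchell. Gilton and Neeman showed that such conditions exist for the forcing which adds uncountably many Cohen reals and then forces with a $\si$-closed poset (see \cite[Lemma 3.2]{lm}). The next lemma adapts their idea to $\QQ$: a Cohen function outside $N$ selects a descending sequence of terms inside $N$.

\begin{lemma}\label{strong}
If $N$ is suitable, then every $r_0\in\QQ\cap N$ has a strongly $N$-generic extension in $\QQ$.
\end{lemma}

\begin{proof}
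Call a term \emph{upper} if its domain is disjoint from $\de$, and call $t\res[\de,\ka)$ the \emph{upper term of} $(p,t)$. Fix $\zeta\in[\de,(\de^+)^V)\setminus N$. Since $\de$ is a limit cardinal of $V$, the domain of every upper term lies above $\zeta$.

For upper terms, write $t'\leq^*t$ if $(\emptyset,t')\leq(\emptyset,t)$. They have two properties.
\begin{enumerate}[(a)]
\item Every $\leq^*$-descending sequence of length $<\mu$ has a lower bound.
\item Given $t$ and $t'$, there is a $t''\leq^*t$ such that, for all $p\in\CC_\ka$, if $(p,t')\leq(p,t)$ then $(p,t'')\leq(p,t')$.
\end{enumerate}
In (a), the sequence belongs to $V$, and we take names for the unions. In (b), for $\al\in\dom t\cup\dom t'$ we let $t''(\al)$ name $t'(\al)$ if $t'(\al)\supset t(\al)$, and $t(\al)$ otherwise. Missing values are read as $\emptyset$.

Let $\langle t^i:i<\mu\rangle\in W$ list the upper terms in $N$. Using (a), (b) and the suitability of $N$, choose in $W$ upper terms $t_u\in N$ for $u\in{}^{<\mu}\mu$ as follows: $t_\emptyset$ is the upper term of $r_0$; if $u\subset v$ then $t_v\leq^*t_u$; and $t_{u^\frown i}$ is obtained by applying (b) to $t_u$ and $t^i$.

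By (M2), the family $\langle t_u\rangle$ has a $\CC_\de$-name $\langle\dot t_u\rangle\in V$. We may assume that every condition forces it to be a family of upper terms from $V$ which starts with $t_\emptyset$ and is $\leq^*$-descending along ${}^{<\mu}\mu$. By the $\la$-c.c., the set $d\in V$ of all possible members of their domains has size $\leq\mu$. For $\al\in d$, let $t^*(\al)$ name the union of the interpretations of the names $\dot t_u(\al)$, where $u$ runs over the proper initial segments of the $\zeta$-th Cohen function such that $\al\in\dom\dot t_u$. This is the union of a chain of at most $\mu$ functions of size $\leq\mu$, and it has a $\CC_\al$-name because $\de\leq\zeta<\al$. So $t^*\in V$ is an upper term. Let $q$ result from $r_0$ by replacing its upper term with $t^*$. Then $q\in\QQ$ and $q\leq r_0$.

Let $D\in W$ be dense in $\QQ\cap N$, and let $s=(p,t)\leq q$ in $\QQ$. We must find a member of $D$ compatible with $s$. We may assume that $\zeta\in\dom p$, and we put $u=p(\zeta)$. The condition $(p\res(N\setminus\de),t_u)$ belongs to $\QQ\cap N$, so it has an extension $r=(p',t')\in D$. Let $t^i$ be the upper term of $r$. Take $(p^-,t^-)\in G_\de$ below $s\res\de$ and $r\res\de$ such that $p^-$ forces $\dot t_{u^\frown i}=t_{u^\frown i}$.

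Since $\dom p'\subset N$, $p'\leq p\res(N\setminus\de)$ and $\zeta\notin N$, there is a $p''\leq p,p'$ with $p''\res\de=p^-$ and $p''(\zeta)=u^\frown i$. Then
\[
(p'',t\res[\de,\ka))\leq(p'',t^*)\leq(p'',t_{u^\frown i})\leq(p'',t^i).
\]
The first inequality holds because $s\leq q$, and the second by the definition of $t^*$. The third follows from (b), as $(p'',t^i)\leq(p'',t_u)$. Therefore $(p'',t^-\cup t\res[\de,\ka))$ is a common extension of $s$ and $r$ in $\QQ$.
\end{proof}

\begin{definition}
A set $B\subset\la$ in an extension of $W$ is \emph{tame over $W$} if every $a\in[\la]^\mu\cap W$ has a subset $b\in[a]^\mu\cap W$ such that $b\subset B$ or $b\cap B=\emptyset$.
\end{definition}

The following lemma is the key step. It says that the collapses in $\QQ$ contribute nothing to a tame set.

\begin{lemma}\label{capture}
If $B\in V[G]$ is tame over $W$, then $B\in W[C_S]$ for some $S\in([\ka]^{\leq\mu})^V$.
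\end{lemma}

\begin{proof}
Let $\dot B\in W$ be a $\QQ$-name for $B$, and let $r_0$ be any condition forcing that $\dot B$ is tame over $W$. Choose a suitable $N$ containing $\dot B$ and $r_0$, and a strongly $N$-generic $q\leq r_0$. We show that $q$ forces $\dot B\in W[\dot G\cap N]$. This is enough: by density we then have $B\in W[G\cap N]$ for some suitable $N$, and (M2) applies to $G\cap N$.

Call $r\in\QQ\cap N$ a \emph{reduct} of $s\in\QQ$ if every extension of $r$ in $\QQ\cap N$ is compatible with $s$.

\smallskip
\noindent\textbf{Claim.} \emph{If $n<\la$ and $s_0,s_1\leq q$ force $n\notin\dot B$ and $n\in\dot B$ respectively, then $s_0$ and $s_1$ have no common reduct.}
\smallskip

Suppose that $r$ is a common reduct. Working in $W$, list the extensions of $r$ in $\QQ\cap N$ as $\langle r^i:i<\mu\rangle$. For $j<\mu$, the sequence $\langle r^i:i\leq j\rangle$ is in $N$. By elementarity there are $n_j,s^j_0,s^j_1\in N$ such that
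\[
s^j_0\Vdash n_j\notin\dot B,\qquad s^j_1\Vdash n_j\in\dot B,
\]
and each of $s^j_0,s^j_1$ is compatible with each $r^i$ for $i\leq j$.

As $r$ is compatible with $s_0\leq q$, we can take a $\QQ$-generic filter $H$ over $W$ containing $r$ and $q$. Let $J\in W$ be unbounded in $\mu$, and let $e<2$. Every $r^i$ has a common extension with $s^j_e$ for some $j\in J$, and such an extension can be found in $N$. So the conditions of $\QQ\cap N$ which extend some $s^j_e$ with $j\in J$ are dense below $r$ in $\QQ\cap N$. By strong genericity, $s^j_e\in H$ for some $j\in J$.

Thus $\{n_j:j\in J\}$ meets both $\dot B[H]$ and its complement, for every unbounded $J\in W$. In particular, $j\mapsto n_j$ is constant on no unbounded set, so $a=\{n_j:j<\mu\}$ has size $\mu$. Moreover, every $b\in[a]^\mu\cap W$ meets both $\dot B[H]$ and its complement. This contradicts tameness and proves the Claim.

\smallskip
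Now let $H$ be any generic filter containing $q$. Every $s\in H$ has a reduct in $H$, because the conditions that are reducts of $s$ or are incompatible with $s$ are dense in $\QQ\cap N$. We assert that
\[
\dot B[H]=\{n<\la:\text{some $s\leq q$ forcing $n\in\dot B$ has a reduct in $H\cap N$}\}.
\]
The inclusion from left to right follows from the preceding remark. Suppose that $n$ belongs to the right-hand side, as witnessed by $s$ and its reduct $r\in H$, but $n\notin\dot B[H]$. Some $s_0\leq q$ in $H$ forces $n\notin\dot B$, and $s_0$ has a reduct $r'\in H$. By elementarity, $r$ and $r'$ have a common extension in $N$. It is a reduct of both $s$ and $s_0$, contrary to the Claim. So the equality holds, and $\dot B[H]\in W[H\cap N]$.
\end{proof}

\begin{lemma}\label{tame}
In $V[G]$, let $X$ be an LCS space with $I_0(X)=\la$. There is a limit cardinal $\de$ of $V$, with $\la<\de<\ka$, such that $K\cap\la$ is tame over $V[G_\de]$ for every compact open $K\subset X$.
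\end{lemma}

\begin{proof}
For each $a\in[\la]^\mu$, choose $b(a)$ as in Lemma \ref{unsplit}. For $\ga<\ka$, the model $V[C_\ga]$ has fewer than $\ka$ subsets of $\la$. So, by (M2) and the regularity of $\ka$, there is a strictly increasing sequence $\langle\ga_i:i<\la\rangle$ of cardinals of $V$ in $(\la,\ka)$ such that $a\in V[C_{\ga_i}]$ implies $b(a)\in V[C_{\ga_{i+1}}]$. Let $\de$ be its supremum.

If $a\in[\la]^\mu\cap V[G_\de]$, then by (M2) $a$ belongs to some $V[C_{\ga_i}]$, and hence $b(a)\in V[G_\de]$. Given $K$, we can remove fewer than $\mu$ points from $b(a)$ to obtain a set included in $K$ or disjoint from $K$. By (M1), this set is still in $V[G_\de]$.
\end{proof}

It remains to obtain an independent sequence of compact open sets from copies of a single Cohen name. This strategy is the one used for countable levels in \cite{jsss2,ku}.

\begin{proof}[Proof of Theorem \ref{negative}]
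Work in $V[G]$. Suppose that $X$ is an LCS space and $\langle\al_i:i<\ka\rangle$ is a strictly increasing sequence with $0<|I_{\al_i}(X)|\leq\la$. Discard the levels below $\al_0$ and those from $\sup_i\al_i$ on, and add $\la$ isolated points. In this way we may assume that $I_0(X)=\la$ and that the $\al_i$ are cofinal in $\hgt(X)$.

For $i<\ka$, choose a compact open set $K_i$ meeting $I_{\al_i}(X)$, and put $B_i=K_i\cap\la$. By Lemmas \ref{tame} and \ref{capture}, there are $\de<\ka$ and sets $S_i\in([\ka]^{\leq\mu})^V$ with $B_i\in V[G_\de][C_{S_i}]$. Fodor's lemma, applied to the ordinals of cofinality $\la$, gives a $\ga\in[\de,\ka)$ and a set $E\subset\ka\setminus\ga$ of size $\ka$ such that $S_i\cap i\subset\ga$ for $i\in E$. Put $W'=V[G_\ga]$. We shrink $E$ three times, keeping its size equal to $\ka$.

First, we make the sets $T_i=(S_i\setminus i)\cup[i,i+\mu)$, for $i\in E$, pairwise disjoint. A bijection in $V$ between $T_i$ and $\mu$ turns $C_{T_i}$ into a filter $c_i$ on $\CC=\CC_\mu$, and $B_i\in W'[c_i]$. By (M3), $c_i$ is generic over $V[G_i]$, and any finitely many of the $c_i$ are mutually generic over $W'$.

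Second, since $\ka$ is inaccessible in $W'$, we may assume that there is one $\CC$-name $\dot B\in W'$ with $B_i=\dot B[c_i]$ for all $i\in E$.

Third, $W'$ has fewer than $\ka$ subsets of $\la$, and each compact subset of $X$ misses $I_{\al_j}(X)$ for all large $j$. So we can fix $j<\ka$ such that
\begin{equation}\label{low}
\text{if $A\in W'$, $A\subset\la$ and $\overline A$ is compact, then $\overline A\cap I_{\al_j}(X)=\emptyset$.}
\end{equation}
Each $K_i$ with $i>j$ meets $I_{\al_j}(X)$, and this level has size $\leq\la$. We may therefore assume that one point $y\in I_{\al_j}(X)$ belongs to $K_i$ for all $i\in E$.

Let $P$ be the set of those $p\in\CC$ that belong to $c_i$ for $\ka$ many $i\in E$. As $|\CC|=\mu$, all large $i\in E$ satisfy $c_i\subset P$ and, by (M2), $P\in V[G_i]$. For such an $i$, the filter $c_i$ meets the dense set
\[
\{p\in\CC:p\notin P\text{ or every }p'\leq p\text{ is in }P\}.
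\]
Hence there is a $p^*$ such that every $p\leq p^*$ is in $P$.

We claim that for any $p_0,\dots,p_{k-1}\leq p^*$ there is an $n<\la$ such that none of the $p_l$ decides ``$n\in\dot B$''. For $l<k$, choose $i(l)\in E$ with $p_l\in c_{i(l)}$, and put
\[
A_l=\{n<\la:p_l\Vdash n\in\dot B\}.
\]
Then $A_l\in W'$ and $A_l\subset K_{i(l)}$, so $y\notin\overline{A_l}$ by \eqref{low}. Thus $\bigcap_{l<k}(K_{i(l)}\setminus\overline{A_l})$ is a neighbourhood of $y$, and it contains an isolated point $n$. The condition $p_l$ does not force $n\in\dot B$, since $n\notin A_l$. It does not force $n\notin\dot B$, since $n\in B_{i(l)}$. This proves the claim.

It follows that, for every $s\in2^k$, the following set is dense below $(p^*,\dots,p^*)$ in $\CC^k$: the set of all $(p_0,\dots,p_{k-1})$ for which there is an $n$ such that $p_l\Vdash n\in\dot B$ when $s(l)=1$ and $p_l\Vdash n\notin\dot B$ when $s(l)=0$. This set belongs to $W'$. Choose distinct $i_0,i_1,\ldots\in E$ with $p^*\in c_{i_l}$ for all $l<\om$. By mutual genericity,
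\[
\bigcap_{s(l)=1}K_{i_l}\setminus\bigcup_{s(l)=0}K_{i_l}\neq\emptyset
\]
for every $s\in2^{<\om}$ with $s(0)=1$. These sets form a Cantor scheme in $X$, which is impossible.
\end{proof}

If we take $V=L$, $\mu=\om$ and $\ka$ the least inaccessible cardinal, then the $\om_2$ of the extension is not Mahlo in $L$, and so $\square_{\om_1}$ holds there by a theorem of Jensen. Thus even $\square_{\om_1}$ does not imply that there is an $\om_1$-thin-tall space.

\section{A construction of thin-tall spaces from cardinal arithmetic}

We now turn to the positive result.

\begin{theorem}\label{positive}
Let $\la$ be an uncountable cardinal with $2^{<\la}=\la$. If $\la$ is regular, or if $\square_\la$ holds, then there is an LCS space $X$ with $\CS(X)=\langle\la\rangle_{\la^+}$. In particular, CH implies that there is an LCS space of width $\om_1$ and height $\om_2$.
\end{theorem}

The hypotheses will be used only to obtain a function of the following kind.

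\begin{definition}
Let $e:[\la^+]^2\to\la$. For $\be<\la^+$ and $\xi<\la$, put
\[
D_\xi(\be)=\{\be\}\cup\{\al<\be:e(\al,\be)<\xi\}.
\]
We call $\xi$ \emph{good for} $\be$ if $D_\xi(\al)=D_\xi(\be)\cap(\al+1)$ for every $\al\in D_\xi(\be)$. An \emph{isomorphism} between subsets of $\la^+$ is an increasing bijection preserving the values of $e$. We call $e$ \emph{lean} if the following hold:
\begin{enumerate}
\item for every $\be<\la^+$, unboundedly many $\xi<\la$ are good for $\be$;
\item the sets $D_\xi(\be)$ with $\xi$ good for $\be$ have at most $\la$ isomorphism types.
\end{enumerate}
\end{definition}

\begin{lemma}\label{leanexists}
Under the hypotheses of Theorem \ref{positive}, there is a lean function.
\end{lemma}

\begin{proof}
Suppose that $\la$ is regular, and choose $e$ with each $e(\cdot,\be)$ one-to-one on $\be$. We argue as in Shelah's construction of partial squares. Fix $\be$. For each $\al<\be$, the equality $D_\xi(\al)\cap\al=D_\xi(\be)\cap\al$ holds for a club of $\xi<\la$. Index this club by $e(\al,\be)$. Every member of the diagonal intersection is good for $\be$.

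Suppose that $\square_\la$ holds. Then Todorcevic's function $\rho:[\la^+]^2\to\la$ (see \cite[Chapter 7]{to}) satisfies $|\{\al<\be:\rho(\al,\be)\leq\xi\}|\leq|\xi|+\om$ and, for $\al<\be<\ga$,
\[
\rho(\al,\ga)\leq\max\{\rho(\al,\be),\rho(\be,\ga)\},\qquad
\rho(\al,\be)\leq\max\{\rho(\al,\ga),\rho(\be,\ga)\}.
\]
For $e=\rho$, these inequalities make every $\xi$ good for every $\be$.

In both cases, if $\xi$ is good for $\be$, then $|D_\xi(\be)|<\la$ and the values of $e$ on $D_\xi(\be)$ are below $\xi$. So there are at most $2^{<\la}=\la$ isomorphism types.
\end{proof}

Theorem \ref{positive} is therefore a consequence of the next result.

\begin{theorem}\label{lean}
If there is a lean function $e:[\la^+]^2\to\la$, then there is an LCS space $X$ with $\CS(X)=\langle\la\rangle_{\la^+}$.
\end{theorem}

As in \cite{jsss1}, the space will come from a well-founded family of sets closed under intersections, and its isolated points will record small pieces of the structure being built. The new ingredients are the use of finite words in these pieces, a well-quasi-ordering argument for well-foundedness, and a count that applies to every level.

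Fix a lean $e$. Suppose that $\xi$ is good for $\be$ and $\al\in D_\xi(\be)\cap\be$. The pair $\si$ consisting of $\xi$ and the isomorphism type of $D_\xi(\be)$ with the distinguished point $\al$ will be called a \emph{letter} of \emph{stage} $\xi$, and we put $f_\si(\be)=\al$. Since $\si$ and $\be$ determine $\al$, each letter $\si$ gives a regressive partial function $f_\si$ on $\la^+$. Let $\Sigma$ be the set of letters. As $e$ is lean, $|\Sigma|=\la$.

\begin{lemma}\label{letters}
\begin{enumerate}[(a)]
\item If $\al<\be<\la^+$, there are letters $\si$ of arbitrarily large stage below $\la$ with $f_\si(\be)=\al$.
\item Let $\eta$ be good for $\be$ and $\be'$, let $h:D_\eta(\be)\to D_\eta(\be')$ be an isomorphism, and let $\al\in D_\eta(\be)$ and $\xi\leq\eta$. Then $D_\xi(\al)\subset D_\eta(\be)$ and $h[D_\xi(\al)]=D_\xi(h(\al))$. For a letter $\si$ of stage $\xi$, $f_\si(\al)$ is defined if and only if $f_\si(h(\al))$ is defined, and then $f_\si(h(\al))=h(f_\si(\al))$.
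\item If $\eta$ is good for $\be$ and $\si$ has stage $\xi\geq\eta$, then $f_\si$ is defined at no more than one point of $D_\eta(\be)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use any $\xi>e(\al,\be)$ that is good for $\be$.

For (b), note that $D_\xi(\al)\subset D_\eta(\al)\subset D_\eta(\be)$ for all $\al\in D_\eta(\be)$. So the set $D_\xi(\al)$, and whether $\xi$ is good for $\al$, can be read off from the order and the values of $e$ on $D_\eta(\be)$. The same is true for $\be'$.

For (c), suppose that $f_\si$ is defined at two points $\al<\al'$ of $D_\eta(\be)$. Then $\al\in D_\eta(\al')\subset D_\xi(\al')$, and $\xi$ is good for $\al'$. So $D_\xi(\al)$ is a proper initial segment of $D_\xi(\al')$. But $\si$ prescribes the same order type for both sets.
\end{proof}

A \emph{word} is a member of $\Sigma^{<\om}$, and we denote concatenation by juxtaposition. Let $f_\emptyset$ be the identity and $f_{w\si}=f_\si\circ f_w$. For $\be<\la^+$, define
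\[
U_\be=\{w\in\Sigma^{<\om}:f_w(\be)\text{ is defined and equal to }0\}.
\]
Thus $U_0=\{\emptyset\}$, and
\begin{equation}\label{shift}
wz\in U_\be\quad\text{if and only if}\quad f_w(\be)\text{ is defined and }z\in U_{f_w(\be)}.
\end{equation}
For a word $v$ and a set of words $U$, we write $vU=\{vw:w\in U\}$.

If $w=\si_0\cdots\si_{l-1}\in U_\be$, the \emph{corners} of $w$ are the pairs $(f_{w\res j}(\be),\eta_j)$ for $j<l$, where $\eta_j$ is the stage of $\si_j$. We order $\la^+\times\la$ coordinatewise. For $u,w\in U_\be$, write $u\leq_\be w$ if every corner of $u$ is less than or equal to some corner of $w$.

\begin{lemma}\label{dominate}
If $u,w\in U_\be$, $u\leq_\be w$ and $w\in U_{\be'}$, then $u\in U_{\be'}$.
\end{lemma}

\begin{proof}
We may assume that $\be>0$. Let $w=\si_0\cdots\si_{l-1}$, let $\eta_j$ be the stage of $\si_j$, and put $\be_j=f_{w\res j}(\be)$ and $\be'_j=f_{w\res j}(\be')$. For $j<l$, the function $f_{\si_j}$ is defined at $\be_j$ and at $\be'_j$. So $\eta_j$ is good for both, and there is an isomorphism
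\[
h_j:D_{\eta_j}(\be_j)\to D_{\eta_j}(\be'_j).
\]
It sends $\be_j$ to $\be'_j$. Call $j$ a \emph{record} if $\eta_j>\eta_i$ for all $i<j$. In particular, $0$ is a record.

Let $j<k$ be consecutive records. The letters $\si_j,\dots,\si_{k-1}$ have stage $\leq\eta_j$, so Lemma \ref{letters}(b) gives $\be_k\in\dom h_j$ and $h_j(\be_k)=\be'_k$. Hence
\[
\dom h_j\cap(\be_k+1)=D_{\eta_j}(\be_k)\subset\dom h_k.
\]
By Lemma \ref{letters}(b) again, $h_j$ and $h_k$ both map this set increasingly onto $D_{\eta_j}(\be'_k)$, so they agree on it.

For $\ga\leq\be$, let $j(\ga)$ be the last record $j$ with $\ga\leq\be_j$. Passing through consecutive records, we see that if $j$ is a record and $\ga\in\dom h_j$, then $\ga\in\dom h_{j(\ga)}$ and $h_j(\ga)=h_{j(\ga)}(\ga)$. So $h=\bigcup\{h_j:j\text{ is a record}\}$ is a function, and $h(\be)=\be'$.

Suppose that $\ga\in\dom h$, that $\si$ is a letter of stage $\xi$ with $f_\si(\ga)$ defined, and that $(\ga,\xi)\leq(\be_k,\eta_k)$ for some $k<l$. The last record $j\leq k$ satisfies $\ga\leq\be_j$ and $\eta_k\leq\eta_j$, and therefore $\xi\leq\eta_{j(\ga)}$. Applying Lemma \ref{letters}(b) to $h_{j(\ga)}$, we obtain
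\[
f_\si(\ga)\in\dom h\quad\text{and}\quad f_\si(h(\ga))=h(f_\si(\ga)).
\]
Since $u\leq_\be w$, this can be applied to the letters of $u$ in turn, and it gives $f_u(\be')=h(0)$. Applied to the letters of $w$, it gives $h(0)=f_w(\be')=0$.
\end{proof}

For finite non-empty $F\subset\la^+$, put $U_F=\bigcap_{\be\in F}U_\be$. Let $\mathcal A$ consist of $\emptyset$ and all the sets $vU_F$.

\begin{lemma}\label{wf}
$\mathcal A$ is closed under finite intersections and is well-founded under inclusion.
\end{lemma}

\begin{proof}
If neither of $v,v'$ extends the other, then $vU_F\cap v'U_{F'}=\emptyset$. If $v'=vw$, then by \eqref{shift} the intersection is empty unless $f_w$ is defined on all of $F$, and in that case
\begin{equation}\label{meet}
vU_F\cap v'U_{F'}=v'U_{f_w[F]\cup F'}.
\end{equation}

Suppose that $A_0\supsetneq A_1\supsetneq\cdots$ in $\mathcal A$. Applying \eqref{meet} successively to $A_{n+1}=A_n\cap A_{n+1}$, we can write $A_n=v_nU_{F_n}$, where $v_{n+1}=v_nw_n$ and $f_{w_n}[F_n]\subset F_{n+1}$ for some word $w_n$. Then $\min F_{n+1}\leq\min F_n$, with strict inequality if $w_n\neq\emptyset$. After dropping finitely many terms, the $v_n$ are therefore all equal and $F_0\subset F_1\subset\cdots$.

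Fix $\be\in F_0$ and choose $z_n\in U_{F_n}\setminus U_{F_{n+1}}$. The product $\la^+\times\la$ of two well-orders is a well-quasi-order. By Higman's lemma \cite{hi}, the finite sequences from a well-quasi-order are well-quasi-ordered by domination along a subsequence. Applying this to the sequences of corners, we find $m<n$ with $z_m\leq_\be z_n$. Since $z_n\in U_{F_{m+1}}$, Lemma \ref{dominate} gives $z_m\in U_{F_{m+1}}$, a contradiction.
\end{proof}

Let $\mathcal R$ be the ring of sets generated by the sets $vU_\be$, that is, their closure under finite unions and differences. For $\ga<\la^+$, call $K\in\mathcal R$ \emph{$\ga$-low} if it includes no set of the form $vU_\ga$.

\begin{lemma}\label{count}
For each $\ga<\la^+$, at most $\la$ members of $\mathcal R$ are $\ga$-low.
\end{lemma}

\begin{proof}
Let $K$ be $\ga$-low. There are words $v_i$ and ordinals $\be_i$ for $i<n$, and a family $\mathcal J$ of non-empty subsets of $n$, such that
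\[
K=\{w:J(w)\in\mathcal J\},\qquad\text{where } J(w)=\{i<n:w\in v_iU_{\be_i}\}.
\]
Choose $\be$, and $\eta$ good for $\be$, so that $D=D_\eta(\be)$ contains $0,\ga,\be_0,\dots,\be_{n-1}$ and all letters of the $v_i$ have stage $\leq\eta$. The \emph{code} of $K$ consists of $\langle v_i:i<n\rangle$, $\mathcal J$, $\eta$, and the isomorphism type of $D$ with the distinguished points $\ga,\be_0,\dots,\be_{n-1}$. There are at most $\la$ codes. By symmetry, it suffices to show that $K\subset K'$ whenever $K'$ is a $\ga$-low set with the same code.

Denote the data of $K'$ with primes, and let $h:D\to D'$ be the isomorphism. We have $h(\be_i)=\be'_i$ and $h(\ga)=\ga$. Since $D\cap(\ga+1)=D_\eta(\ga)=D'\cap(\ga+1)$, the map $h$ is the identity on this set.

Let $w\in K$. We show that $J'(w)=J(w)$. Write $w=uz$, where $u$ is the longest initial segment of $w$ whose letters have stage $\leq\eta$. Let $L$ be the set of $i<n$ such that $u=v_iu_i$ for some word $u_i$ and $\al_i=f_{u_i}(\be_i)$ is defined. By Lemma \ref{letters}(b), each $\al_i$ is in $D$, and the primed data give the same set $L$ and the ordinals $h(\al_i)$. Suppose that a word $x$ is empty or begins with a letter of stage $>\eta$. Then $v_i$ is an initial segment of $ux$ only if it is one of $u$, so \eqref{shift} gives
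\begin{equation}\label{pattern}
J(ux)=\{i\in L:x\in U_{\al_i}\},\qquad J'(ux)=\{i\in L:x\in U_{h(\al_i)}\}.
\end{equation}

If $z$ is empty, then $J(w)=J'(w)$, because $h(0)=0$ and the empty word belongs to $U_\al$ only for $\al=0$.

Suppose that $z$ is not empty. Since $J(w)\neq\emptyset$, we have $z\in U_\al$ for some $\al\in\{\al_i:i\in L\}$. By \eqref{pattern} and Lemma \ref{letters}(c), every $x\in U_\al$ that begins with a letter of stage $>\eta$ satisfies
\[
J(ux)=\{i\in L:\al_i=\al\}=J(w),
\]
and hence $ux\in K$. If $\al>\ga$, then Lemma \ref{letters}(a) gives a letter $\si$ of stage $>\eta$ with $f_\si(\al)=\ga$, and so $u\si U_\ga\subset K$. This is impossible, as $K$ is $\ga$-low. Thus $\al\leq\ga$ and $h(\al)=\al$. Now \eqref{pattern} and Lemma \ref{letters}(c), applied to $D'$, give $J'(w)=\{i\in L:h(\al_i)=\al\}=J(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lean}]
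Let $Y$ be the Stone space of the Boolean ring $\mathcal R$. Its points are the ultrafilters of $\mathcal R$, it is locally compact and Hausdorff, and its compact open sets are the sets $[K]=\{y\in Y:K\in y\}$ for $K\in\mathcal R$.

Every member of $\mathcal R$ is covered by finitely many generators. So each $y\in Y$ contains a member of $\mathcal A$, and by Lemma \ref{wf} it contains a least one, $A(y)$. The set $A(y)$ determines $y\cap\mathcal A$, and hence $y$. Given a non-empty $Z\subset Y$, choose $y\in Z$ with $A(y)$ minimal. Then $Z\cap[A(y)]=\{y\}$. Thus $Y$ is scattered.

Next, we check by induction on $\al<\la^+$ that $[vU_\al]$ meets $Y^{(\al)}$ for every word $v$. For $\al=0$ this holds because $vU_0=\{v\}$. If $\be<\al$, then by Lemma \ref{letters}(a) the set $vU_\al$ includes infinitely many pairwise disjoint sets $v\si U_\be$. So the compact set $[vU_\al]$ contains infinitely many points of $Y^{(\be)}$, and hence it meets $Y^{(\be+1)}$. By compactness it meets $\bigcap_{\be<\al}Y^{(\be+1)}=Y^{(\al)}$.

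Fix $\al<\la^+$. The $\la$ pairwise disjoint open sets $[\si U_\al]$, for $\si\in\Sigma$, all meet $Y^{(\al)}$, and hence $I_\al(Y)$. So $|I_\al(Y)|\geq\la$. On the other hand, for each $y\in I_\al(Y)$ there is a $K\in\mathcal R$ with $[K]\cap Y^{(\al)}=\{y\}$. By the preceding paragraph, $K$ is $(\al+1)$-low. So $|I_\al(Y)|\leq\la$ by Lemma \ref{count}. The open subspace $X=\bigcup_{\al<\la^+}I_\al(Y)$ has the required cardinal sequence.
\end{proof}

A function that is lean in an inner model with the correct $\la^+$ is also lean in $V$. This gives two further consequences.

\begin{corollary}
If $0^\#$ does not exist, then there is a $\la$-thin-tall space for every singular cardinal $\la$.
\end{corollary}

\begin{proof}
By Jensen's covering lemma, $(\la^+)^L=\la^+$. Since GCH and $\square_\la$ hold in $L$, we can apply Lemma \ref{leanexists} in $L$ and Theorem \ref{lean} in $V$.
\end{proof}

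\begin{corollary}
The statement ``there is no LCS space of width $\om_1$ and height $\om_2$'' is equiconsistent over ZFC with the existence of an inaccessible cardinal.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{negative} for $\mu=\om$. The other can be derived from \cite{km}, or directly as follows. If $\om_2$ is not inaccessible in $L$, then it is a successor cardinal of $L$. So there is an $A\subset\om_1$ such that $L[A]$ computes $\om_1$ and $\om_2$ correctly. As CH holds in $L[A]$, Lemma \ref{leanexists} gives a lean function there, and Theorem \ref{lean} gives the space in $V$.
\end{proof}

\end{document}
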